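\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Degree growth in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

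\begin{abstract}
Let $f$ be a dominant rational selfmap of a projective variety of dimension $d$, in any characteristic, with dynamical degrees $\la_0,\dots,\la_d$. We show that the $p$-th degree of $f^n$ equals $\la_p^n$ up to a factor that is at most polynomial in $n$, and we find the optimal exponent. In particular, the degrees of the iterates grow either exponentially or at most like $n^{2d-2}$. When $\la_p^2>\la_{p-1}\la_{p+1}$, we obtain an asymptotic formula with exponentially small relative error. These results also hold for meromorphic maps of compact K\"ahler manifolds. They are derived from a four-point inequality for intersection numbers and a maximum principle. Using valuations, we also prove an optimal estimate for the attraction rates of a fixed point germ in any dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The aim of this article is to bound, in any dimension, the growth of the degrees of the iterates of a rational map. The bound is optimal, holds in every codimension, and requires no assumption on the map. We also answer the corresponding local question, which concerns the order of vanishing of the iterates of a fixed point germ.

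On surfaces, such questions have been studied with two tools, both developed in local form in the monograph of Favre and Jonsson~\cite{FJ04}. One is the tree of valuations centered at a point. The other is the intersection form on the cohomology of all blowups above that point. In higher dimension the valuations do not form a tree, and the intersection form is not quadratic. As we shall see, enough of each structure remains.

\medskip
Let $X$ be a projective variety of dimension $d\ge2$ over an algebraically closed field, $\om$ an ample class with $(\om^d)=1$, and $f:X\dashrightarrow X$ a dominant rational map. For $0\le p\le d$, the \emph{degrees} of the iterates and the \emph{dynamical degrees} of $f$ are
\[
\deg_p(f^n)=\bigl((f^{n*}\om)^p\cdot\om^{d-p}\bigr)
\quad\text{and}\quad
\la_p=\lim_{n\to\infty}\deg_p(f^n)^{1/n}.
\]
The intersection is computed on a blowup of $X$ on which $f^n$ is a morphism. On $\P^d$, $\deg_1$ is the usual degree. The function $p\mapsto\log\la_p$ is concave. We call $p$ a \emph{vertex} if $p\in\{0,d\}$ or $\la_p^2>\la_{p-1}\la_{p+1}$. Thus $\log\la_p$ is affine between two consecutive vertices.

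\begin{main}\label{TA}
Fix $0\le p\le d$. Let $a$ be the largest vertex $\le p$, and $b$ the smallest vertex $\ge p$. There is a constant $C$ such that
\[
C^{-1}\la_p^n\le\deg_p(f^n)\le C\,n^{2(p-a)(b-p)}\la_p^n
\quad\text{for all $n\ge1$}.
\]
\end{main}

The lower bound is classical. The exponent in the upper bound is attained for every value of $(d,a,p,b)$: see Example~\ref{E-ab}. For $p=1$ we get $\deg_1(f^n)=O(n^{2d-2}\la_1^n)$. Hence \emph{no rational map has intermediate degree growth}: the sequence $\deg_1(f^n)$ is either exponential or $O(n^{2d-2})$.

At a vertex, much more is true.

\begin{main}\label{TB}
Let $a<p<b$ be three consecutive vertices. There is a constant $C_p>0$ such that
\[
\deg_p(f^n)=C_p\la_p^n+O\bigl(n^{b-a-2}(\la_{p-1}\la_{p+1})^{n/2}\bigr).
\]
\end{main}

At the other extreme are the maps with $\la_1=1$, whose only vertices are $0$ and $d$. For these we control all mixed degrees, with an explicit constant.

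\begin{main}\label{TC}
Suppose $\la_1=1$. There is a constant $M$ such that
\[
(f^{n_1*}\om\cdots f^{n_d*}\om)\le\prod_{i<j}\bigl(1+M|n_i-n_j|\bigr)^2
\quad\text{for all $n_1,\dots,n_d\in\N$}.
\]
In particular, the volume of $\om+f^*\om+\dots+f^{n*}\om$ is $O(n^{d^2})$. When $X=\P^d$ and $f$ has degree $m$, one may take $M=d^{d+1}m^{d(d-1)}$.
\end{main}

Finally, let $f$ be a formal fixed point germ in dimension $d$, none of whose iterates is constant. Its \emph{attraction rate} $c(f)$ is the lowest degree of a term in its Taylor series. Set $c_\infty=\lim c(f^n)^{1/n}$.

\begin{main}\label{TD}
The number $c_\infty$ is finite, and $c_\infty^{\,n-d+1}\le c(f^n)\le c_\infty^{\,n}$ for all $n\ge0$.
\end{main}

\medskip
Let us explain the method. The tree structure in~\cite{FJ04} reflects an ultrametric inequality for intersections of plane curve germs. This inequality implies that among the three products $(C_i\cdot C_j)(C_k\cdot C_l)$ formed with four distinct branches, the two smallest are equal. In any dimension, the Hodge index theorem supplies a global substitute: the square roots of the three analogous products formed with four nef classes are the sides of a triangle. We apply this to $\om$, $f^*\om$, $f^{n*}\om$ and $f^{(n+1)*}\om$, and obtain
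\begin{equation*}
\left|\log\frac{\deg_p(f^{n+1})\deg_p(f^{n-1})}{\deg_p(f^n)^2}\right|
\le C\,\frac{\sqrt{\deg_{p-1}(f^n)\deg_{p+1}(f^n)}}{\deg_p(f^n)}.
\tag{$*$}
\end{equation*}
Thus concavity in $p$ controls concavity in $n$. At a vertex, the right hand side decays exponentially, and it suffices to sum twice. Between two vertices, $(*)$ is an elliptic inequality in the variables $(p,n)$, resembling the Toda equations, and we conclude by a maximum principle. Theorem~\ref{TD} has a separate proof, based on the partial ordering of valuations and on Abhyankar's inequality.

\medskip
Several cases of these results were known. The degree growth of birational surface maps was determined by Gizatullin~\cite{Gi} and Diller and Favre~\cite{DF01}, and that of polynomial maps of the plane by Favre and Jonsson~\cite{FJ07,FJ11}. For monomial maps, see~\cite{FW,Lin}. Theorem~\ref{TB} for surfaces is due to Boucksom, Favre and Jonsson~\cite{BFJ}. Dang and Favre~\cite{DF21} proved it for $p=1$ in characteristic zero, with a slightly weaker error term, by spectral theory on a Banach space of classes; see also~\cite{AX}. For automorphisms with $\la_1=1$, which act on a finite dimensional cohomology group, the exponent $2p(d-p)$ was found by Dinh, Lin, Oguiso and Zhang~\cite{DLOZ}, and the exponent $d^2$ by Hu and Jiang~\cite{HJ}.

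For general rational maps in dimension three and higher, we know of no earlier upper bound better than $(\la_p+\e)^n$. The alternative between polynomial and exponential growth underlies the use of algebraic entropy as a test of integrability~\cite{BV}. The possibility of intermediate growth is discussed by Urech~\cite{Ur}, and lower bounds for unbounded degree sequences are given in~\cite{Ur,CX,LU}. Silverman~\cite{Si} conjectured that $\deg_1(f^n)/\la_1^n$ is polynomially bounded on $\P^d$, and further that the best exponent is an integer. We prove the first assertion but not the second. In dimension two, Theorem~\ref{TD} with an unspecified constant in place of $c_\infty^{1-d}$ is proved in~\cite{FJ07}; see also~\cite{GR,Reg}.

The four-point inequality itself is not new. It is a form of Ptolemy's inequality in hyperbolic space, and it appears for intersection numbers and Lorentzian polynomials in~\cite{HHMWW,BHKL}. The closest precedent for $(*)$ is the work of Xie~\cite{Xie}, who deduced recursive inequalities between iterates from Siu's inequality in order to bound dynamical degrees from below. Our use of cross-ratios also recalls the avalanche principle of Goldstein and Schlag~\cite{GS}.

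\medskip
The article has five sections and an appendix. Section~\ref{S-gen} lists the facts that we need from intersection theory. In Section~\ref{S-four} we prove the four-point inequality and use it to estimate cross-ratios. Theorems~\ref{TA} and~\ref{TB} are proved in Section~\ref{S-growth}, and Theorem~\ref{TC} in Section~\ref{S-zero}. Section~\ref{S-local}, which can be read independently, contains the proof of Theorem~\ref{TD}. In the appendix we treat K\"ahler manifolds and indicate the limits of the method.

\section{Generalities}\label{S-gen}

In this section we fix notation and recall standard facts. Until Section~\ref{S-local}, $X$ is an irreducible and reduced projective variety of dimension $d\ge2$ over an algebraically closed field $k$, and $f:X\dashrightarrow X$ is a dominant rational map. We write $e=[k(X):f^*k(X)]$. The map need not be separable.

\subsection{Classes}
A \emph{model} is a projective variety $X'$ with a birational morphism onto $X$. Let $N^1(X')$ be the space of numerical classes of $\R$-Cartier divisors on $X'$, and set
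\[
\cC=\varinjlim_{X'}N^1(X'),
\]
the limit being taken under pullback. An element of $\cC$ is called a \emph{class}. The space $\cC$ is a global analogue of the cohomology of the vo\^ute \'etoil\'ee studied in~\cite{FJ04}.

Finitely many classes always live on a common model, so the intersection number $(\a_1\cdots\a_d)$ is well defined. We write $\a\le\b$ if $\b-\a$ is pseudoeffective on some model. We say that $\a$ is \emph{positive} if it is nef and $(\a^d)>0$, that is, if it is nef and big.

Given a model $X'$, there is a model $X''$ such that $f$ induces a morphism $X''\to X'$. This morphism is surjective and generically finite of degree $e$. Pulling back by it defines a linear map $f^*:\cC\to\cC$, and we have $(f^n)^*=(f^*)^n$.

\subsection{Basic properties}
We shall use the following four properties.
\begin{itemize}
\item[(P1)] The map $f^*$ preserves the relation $\le$ and the set of positive classes. Moreover, $(f^*\a_1\cdots f^*\a_d)=e\,(\a_1\cdots\a_d)$.
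\item[(P2)] If $\a\le\b$ and $\gamma$ is a product of $d-1$ positive classes, then $(\a\cdot\gamma)\le(\b\cdot\gamma)$.
\item[(P3)] If $\a,\b$ are positive, then $\a\le t\b$ for some $t>0$. Every class is a difference of two positive classes.
\item[(P4)] If $\gamma$ is a product of $d-2$ positive classes, then the bilinear form $(\a,\b)\mapsto(\a\cdot\b\cdot\gamma)$ has at most one positive eigenvalue on any finite dimensional subspace of $\cC$.
\end{itemize}
See~\cite[\S1.4, \S1.6, \S2.2]{La}, and~\cite{Cu,Da} for positive characteristic. Property (P4) is the Hodge index theorem. By continuity and homogeneity, it is enough to check it when the factors of $\gamma$ are very ample on a model. Bertini's theorem then reduces it to an irreducible surface, which can be desingularized.

It follows from (P2) and (P3) that a product of $d$ positive classes is a positive number. We often apply (P2) to several factors, one at a time.

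\subsection{Degrees}
Fix a positive class $\om$ with $(\om^d)=1$, and set
\[
\om_n=f^{n*}\om,\qquad\deg_p(f^n)=(\om_n^p\cdot\om^{d-p}).
\]
Thus $\deg_0(f^n)=1$ and $\deg_d(f^n)=e^n$. By (P3), we may fix $\tau\ge1$ such that $\tau^{-1}\om\le\om_1\le\tau\om$. By (P1), we then have
\begin{equation}\label{e-tau}
\tau^{-1}\om_n\le\om_{n+1}\le\tau\,\om_n\quad\text{for all $n\ge0$}.
\end{equation}
Throughout, we write $M=d\,\tau^d$.

\begin{example}\label{E-proj}
Suppose $X=\P^d$, $\om$ is the hyperplane class and $f$ has degree $m$. Then $\om_1\le m\om$. Siu's inequality~\cite[Theorem~2.2.15]{La} gives
\[
\om\le d\,\frac{(\om\cdot\om_1^{d-1})}{(\om_1^d)}\,\om_1\le d\,m^{d-1}\om_1.
\]
Hence we may take $\tau=d\,m^{d-1}$ and $M=d^{d+1}m^{d(d-1)}$.
\end{example}

\section{The four-point inequality}\label{S-four}

We now draw from (P4) the estimate on which all our global results depend. We state it first, then recover from it the classical properties of the degrees. The proofs of Lemma~\ref{L-four} and Proposition~\ref{P-cross} are given in Section~\ref{S-proofs}.

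\subsection{Four classes}
\begin{lemma}\label{L-four}
Let $\gamma$ be a product of $d-2$ positive classes, and write $Q(\a,\b)=(\a\cdot\b\cdot\gamma)$. Given positive classes $\a,\a',\b,\b'$, set
\begin{gather*}
A=\sqrt{Q(\a,\b)Q(\a',\b')},\qquad B=\sqrt{Q(\a,\b')Q(\a',\b)},\\
C=\sqrt{Q(\a,\a')Q(\b,\b')}.
\end{gather*}
Then $|A-B|\le C$.
\end{lemma}

\subsection{Cross-ratios}
Fix $p,q\ge1$ with $p+q=d$. Let $\a,\a'$ be $p$-tuples and $\b,\b'$ be $q$-tuples of positive classes. We abbreviate $(\a_1\cdots\a_p\cdot\b_1\cdots\b_q)$ to $(\a\cdot\b)$, and define the \emph{cross-ratio}
\[
[\a,\a';\b,\b']=\log\frac{(\a\cdot\b)(\a'\cdot\b')}{(\a\cdot\b')(\a'\cdot\b)}.
\]
For $1\le i\le p$ and $1\le j\le q$, let $\gamma_{ij}$ be the product of the $d-2$ entries of $\a$ and $\b$ other than $\a_i$ and $\b_j$. Set
\[
\kappa_{ij}=\frac{\sqrt{(\a_i^2\cdot\gamma_{ij})(\b_j^2\cdot\gamma_{ij})}}{(\a\cdot\b)}.
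\]

\begin{proposition}\label{P-cross}
The following estimates hold.
\begin{itemize}
\item[(i)] If all the entries of $\a'$ and $\b'$ are equal to the same class, then
\[
[\a,\a';\b,\b']\le pq\log4.
\]
\item[(ii)] If $t\ge1$ is such that $t^{-1}\a_i\le\a_i'\le t\a_i$ and $t^{-1}\b_j\le\b_j'\le t\b_j$ for all $i,j$, then
\[
\bigl|[\a,\a';\b,\b']\bigr|\le2t^{2d}\sum_{i,j}\kappa_{ij}.
\]
\end{itemize}
\end{proposition}

Assertion (i) is a version of the reverse Khovanskii-Teissier inequality, see~\cite{LX,Da}. The point of (ii) is that the cross-ratio tends to zero with the $\kappa_{ij}$, whatever the value of $t$.

\subsection{Dynamical degrees}
The next result is well known~\cite{DS,Tr,Da}. It contains the lower bound in Theorem~\ref{TA}.

\begin{corollary}\label{C-basic}
For each $p$, the limit $\la_p=\lim\deg_p(f^n)^{1/n}$ exists, and $\deg_p(f^n)\ge4^{-p(d-p)}\la_p^n$. We have $\la_p\ge1$, and $p\mapsto\log\la_p$ is concave. Moreover,
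\begin{equation}\label{e-rough}
(\om_{n_1}\cdots\om_{n_d})\le4^{d(d-1)}\prod_{i=1}^d\deg_1(f^{n_i})
\quad\text{for all $n_1,\dots,n_d\in\N$}.
\end{equation}
\end{corollary}

\begin{proof}
Let $0<p<d$. Apply Proposition~\ref{P-cross}(i) with $\a_i=\om_{n+m}$, $\b_j=\om$ and $\a_i'=\b_j'=\om_m$. By (P1), we get
\[
\deg_p(f^{n+m})\le4^{pq}\deg_p(f^n)\deg_p(f^m).
\]
Fekete's lemma gives the existence of $\la_p$ and the lower bound. Property (P4) implies $\deg_{p-1}(f^n)\deg_{p+1}(f^n)\le\deg_p(f^n)^2$, hence $\deg_p(f^n)\ge1$, and the assertions on $\la_p$ follow.

Now apply (i) with $p=1$ and $\a_1'=\b_j'=\om$. It shows that replacing a factor $\om_n$ by $\om$ in a product of positive classes divides this product by at most $4^{d-1}\deg_1(f^n)$. Doing so $d$ times proves~\eqref{e-rough}.
\end{proof}

\subsection{Proofs}\label{S-proofs}
\begin{proof}[Proof of Lemma~\ref{L-four}]
Let $G$ be the Gram matrix of $\a,\a',\b,\b'$ with respect to $Q$, and let $G_0$ be obtained from $G$ by replacing the diagonal entries by zero. By (P4), $G$ has at most one positive eigenvalue. Since $G-G_0$ is positive semidefinite, the same is true of $G_0$. The trace of $G_0$ vanishes. Hence either $G_0$ is singular, or it has one positive and three negative eigenvalues. In both cases $\det G_0\le0$. Expanding the determinant, we find
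\begin{align*}
\det G_0&=A^4+B^4+C^4-2A^2B^2-2B^2C^2-2C^2A^2\\
&=\bigl((A-B)^2-C^2\bigr)\bigl((A+B)^2-C^2\bigr).
\end{align*}
The first factor is the smaller one, so it is nonpositive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-cross}]
We pass from $\a$ to $\a'$ and from $\b$ to $\b'$ one entry at a time. For $0\le i\le p$ and $0\le j\le q$, set
\[
F(i,j)=\log(\a_1'\cdots\a_i'\cdot\a_{i+1}\cdots\a_p\cdot\b_1'\cdots\b_j'\cdot\b_{j+1}\cdots\b_q).
\]
The cross-ratio equals $F(p,q)-F(p,0)-F(0,q)+F(0,0)$. It is therefore the sum, over $1\le i\le p$ and $1\le j\le q$, of the numbers
\[
\delta_{ij}=F(i,j)-F(i-1,j)-F(i,j-1)+F(i-1,j-1).
\]
Fix $i$ and $j$. The four intersection numbers occurring in $\delta_{ij}$ have $d-2$ factors in common. Let $\gamma$ be their product, and apply Lemma~\ref{L-four} to $\gamma$ and to $\a_i,\a_i',\b_j,\b_j'$. In the notation of the lemma, $\delta_{ij}=2\log(A/B)$.

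In case (i) we have $\a_i'=\b_j'$, so $C=B$. Thus $A\le2B$ and $\delta_{ij}\le\log4$.

In case (ii), property (P2) gives
\[
\min\{A,B\}\ge t^{-d}(\a\cdot\b)
\quad\text{and}\quad
C\le t^d\sqrt{(\a_i^2\cdot\gamma_{ij})(\b_j^2\cdot\gamma_{ij})}.
\]
Hence
\[
|\delta_{ij}|\le\frac{2|A-B|}{\min\{A,B\}}\le\frac{2C}{\min\{A,B\}}\le2t^{2d}\kappa_{ij}.
\]
Summing over $i$ and $j$ proves both assertions.
\end{proof}

\section{Degree growth}\label{S-growth}

In this section we prove Theorems~\ref{TA} and~\ref{TB}. We begin with the inequality $(*)$ of the introduction. From it we deduce Theorem~\ref{TA}, first at the vertices and then between them. We then return to the vertices to find the error term, and end with examples.

\subsection{Second differences}
For a sequence $u$, write
\[
\partial^2u(n)=u(n+1)+u(n-1)-2u(n).
\]
Fix $0<p<d$, let $q=d-p$, and set
\[
\kappa_p(n)=\frac{\sqrt{\deg_{p-1}(f^n)\deg_{p+1}(f^n)}}{\deg_p(f^n)}.
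\]
Given a $p$-tuple $\a$ and a $q$-tuple $\b$ of classes, we write $J_n(\a,\b)=(f^{n*}\a\cdot\b)$, where $f^{n*}$ is applied to each entry.

\begin{proposition}\label{P-second}
For all $n\ge1$ we have
\begin{equation}\label{e-key}
\bigl|\partial^2\log\deg_p(f^n)\bigr|\le M^2\kappa_p(n).
\end{equation}
More generally, for fixed tuples $\a,\a',\b,\b'$ of positive classes,
\begin{equation}\label{e-gen}
[f^{n*}\a,f^{n*}\a';\b,\b']=O(\kappa_p(n))
\quad\text{and}\quad
\partial^2\log J_n(\a,\b)=O(\kappa_p(n)).
\end{equation}
\end{proposition}

\begin{proof}
By (P1), for $n\ge1$,
\begin{gather*}
J_n(f^*\a,f^*\b)=eJ_n(\a,\b),\qquad J_n(\a,f^*\b)=eJ_{n-1}(\a,\b),\\
J_n(f^*\a,\b)=J_{n+1}(\a,\b).
\end{gather*}
The factors $e$ cancel in the cross-ratio, and we obtain
\begin{equation}\label{e-cancel}
[f^{n*}\a,f^{(n+1)*}\a;\b,f^*\b]=-\partial^2\log J_n(\a,\b).
\end{equation}

Suppose all the entries of $\a$ and $\b$ equal $\om$. By~\eqref{e-tau}, Proposition~\ref{P-cross}(ii) applies to the left hand side with $t=\tau$, and each $\kappa_{ij}$ equals $\kappa_p(n)$. As $2pq\,\tau^{2d}\le M^2$, this proves~\eqref{e-key}.

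In general, (P3) shows that the entries of $\a,\a',\b,\b'$ all lie between $t^{-1}\om$ and $t\om$ for some $t\ge1$. The entries of $f^{n*}\a$ and $f^{n*}\a'$ then lie between $t^{-1}\om_n$ and $t\om_n$. Thus Proposition~\ref{P-cross}(ii) applies with $t^2$ in place of $t$, and $\kappa_{ij}\le t^{2d}\kappa_p(n)$ by (P2). This gives the first estimate in~\eqref{e-gen}. The second follows from the first and~\eqref{e-cancel}.
\end{proof}

\subsection{At a vertex}
\begin{proposition}\label{P-vertex}
If $p$ is a vertex, then $\deg_p(f^n)/\la_p^n$ converges to a positive real number.
\end{proposition}

This is a consequence of the following elementary fact.

\begin{lemma}\label{L-sum}
Let $u$ be a real sequence such that $u(n)/n\to\ell$ and $\partial^2u(n)=O(n^\nu\theta^n)$, where $\nu\ge0$ and $0<\theta<1$. Then $u(n)=n\ell+u_\infty+O(n^\nu\theta^n)$ for some $u_\infty\in\R$.
\end{lemma}

\begin{proof}
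We have $\sum_{j\ge n}j^\nu\theta^j=O(n^\nu\theta^n)$. Summing once shows that $u(n+1)-u(n)$ converges, with error $O(n^\nu\theta^n)$. The limit must be $\ell$. Summing a second time gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-vertex}]
For $p=0$ and $p=d$ the sequence is constant. Otherwise $\kappa_p(n)^{1/n}$ converges to $\sqrt{\la_{p-1}\la_{p+1}}/\la_p<1$, so $\kappa_p(n)=O(\theta^n)$ for some $\theta<1$. By~\eqref{e-key}, Lemma~\ref{L-sum} applies to $u(n)=\log\deg_p(f^n)$.
\end{proof}

\subsection{Between two vertices}
Our barrier is built from the function
\[
\psi(t)=2\log(1+Mt),\qquad t\ge0.
\]
For an integer $t\ge1$ we have $(1+M(t-1))(1+M(t+1))=(1+Mt)^2-M^2$. Hence
\begin{equation}\label{e-psi}
-\partial^2\psi(t)=-2\log\left(1-\frac{M^2}{(1+Mt)^2}\right)\ge2M^2\exp(-\psi(t)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{TA}]
By Corollary~\ref{C-basic} and Proposition~\ref{P-vertex}, it remains to prove the upper bound for $a<p<b$, where $a$ and $b$ are consecutive vertices. For $a\le p\le b$ and $n\ge0$, set
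\[
x_p(n)=\log\deg_p(f^n)-n\log\la_p.
\]
Then $x_p(0)=0$ and $x_p(n)=o(n)$. By Proposition~\ref{P-vertex}, there is a constant $K\ge0$ such that $x_a(n),x_b(n)\le K$ for all $n$. Since $\log\la_p$ is affine on $[a,b]$, the inequality~\eqref{e-key} implies
\begin{equation}\label{e-toda}
-\partial^2x_p(n)\le M^2\exp\Bigl(\tfrac12x_{p-1}(n)+\tfrac12x_{p+1}(n)-x_p(n)\Bigr)
\end{equation}
for $a<p<b$ and $n\ge1$.

Fix $\e>0$, write $w_p=(p-a)(b-p)$, and set
\[
y_p(n)=K+w_p\,\psi(n)+\e n.
\]
We claim that $x\le y$. Suppose not. As $x_p(n)-y_p(n)\to-\infty$ when $n\to\infty$, the function $x-y$ has a positive maximum, attained at some point $(p,n)$. We have $x\le y$ when $n=0$ and when $p\in\{a,b\}$. Therefore $n\ge1$ and $a<p<b$.

First compare $(p,n)$ with $(p\pm1,n)$. Since $\frac12w_{p-1}+\frac12w_{p+1}-w_p=-1$, maximality gives
\[
\tfrac12x_{p-1}(n)+\tfrac12x_{p+1}(n)-x_p(n)
\le\tfrac12y_{p-1}(n)+\tfrac12y_{p+1}(n)-y_p(n)=-\psi(n).
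\]
By~\eqref{e-toda}, we infer $-\partial^2x_p(n)\le M^2\exp(-\psi(n))$.

Next compare $(p,n)$ with $(p,n\pm1)$. Since $w_p\ge1$, maximality and~\eqref{e-psi} give
\[
-\partial^2x_p(n)\ge-\partial^2y_p(n)=-w_p\,\partial^2\psi(n)\ge2M^2\exp(-\psi(n)).
\]
These two inequalities are incompatible, which proves the claim. Letting $\e\to0$, we conclude that
\[
\deg_p(f^n)\le\exp(K)\,(1+Mn)^{2(p-a)(b-p)}\la_p^n.\qedhere
\]
\end{proof}

\subsection{The error term}
Theorem~\ref{TB} is a special case of the next result. It says that on products of $p$ classes, the normalized iterates $\la_p^{-n}f^{n*}$ converge weakly to an operator of rank one.

\begin{theorem}\label{T-gap}
Let $a<p<b$ be three consecutive vertices. There exist multilinear forms $\ell^+$ on $\cC^p$ and $\ell^-$ on $\cC^{d-p}$, taking positive values on tuples of positive classes, such that
\[
(f^{n*}\a\cdot\b)=\ell^+(\a)\,\ell^-(\b)\,\la_p^n
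+O\bigl(n^{b-a-2}(\la_{p-1}\la_{p+1})^{n/2}\bigr)
\]
for any fixed $\a\in\cC^p$ and $\b\in\cC^{d-p}$.
\end{theorem}

\begin{proof}
Write $\nu=b-a-2$ and $\theta=\sqrt{\la_{p-1}\la_{p+1}}/\la_p<1$. Theorem~\ref{TA} gives
\[
\deg_{p-1}(f^n)=O(n^{2(p-1-a)}\la_{p-1}^n),\qquad
\deg_{p+1}(f^n)=O(n^{2(b-p-1)}\la_{p+1}^n).
\]
Together with the lower bound for $\deg_p(f^n)$, this yields $\kappa_p(n)=O(n^\nu\theta^n)$.

Suppose that the entries of $\a$ and $\b$ are positive. By (P1)--(P3), the ratio of $J_n(\a,\b)$ to $\deg_p(f^n)$ is bounded away from $0$ and $\infty$. By~\eqref{e-gen} and Lemma~\ref{L-sum}, there is a number $J(\a,\b)>0$ such that
\[
\la_p^{-n}J_n(\a,\b)=J(\a,\b)+O(n^\nu\theta^n).
\]
By (P3) and multilinearity, such an expansion holds for all tuples, and $J$ is multilinear. Let $\om$ also denote the constant tuples with entries $\om$. Passing to the limit in the first estimate of~\eqref{e-gen}, we get
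\[
J(\a,\b)\,J(\om,\om)=J(\a,\om)\,J(\om,\b)
\]
for tuples of positive classes, hence for all tuples. We may therefore take $\ell^+(\a)=J(\a,\om)$ and $\ell^-(\b)=J(\om,\b)/J(\om,\om)$.
\end{proof}

\begin{remark}
Let $f$ be a dominant polynomial map of affine space with $\la_1^2>\la_2$, and let $\om$ be the hyperplane class on $\P^d$. A nonconstant polynomial $P$ defines a rational map to $\P^1$. If $\a_P$ is the pullback of the class of a point, then $(f^{n*}\a_P\cdot\om^{d-1})=\deg(P\circ f^n)$. Hence the limit
\[
v(P)=-\lim_{n\to\infty}\la_1^{-n}\deg(P\circ f^n)
\]
exists. It is a nontrivial valuation, and $f_*v=\la_1v$. This recovers the eigenvaluation of~\cite{DF21,AX}, in any characteristic.
\end{remark}

\subsection{Examples}
\begin{example}\label{E-ab}
Let $E$ be an elliptic curve, $X=E^d$, and $f$ the endomorphism given by a nonsingular integer matrix $A$. Take $\om$ proportional to the product polarization. For $t\in\R$, the volume of $t\om+\om_n$ is $\det(tI+(A^n)^{\mathrm T}A^n)$. Hence
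\[
\tbinom dp\deg_p(f^n)=\|\Lambda^pA^n\|^2,
\]
where the norm is the Hilbert-Schmidt norm. Let $A$ be a direct sum of Jordan blocks whose eigenvalues are distinct positive integers, in decreasing order. The vertices are then the partial sums of the sizes of the blocks. The $r$-th exterior power of a Jordan block of size $s$ has largest Jordan block of size $r(s-r)+1$. It follows that $\deg_p(f^n)$ is comparable to $n^{2(p-a)(b-p)}\la_p^n$ for every $p$. Thus Theorem~\ref{TA} is optimal for every possible set of vertices.
\end{example}

\begin{example}
Take $k=\C$, $d=3$, $A$ a unipotent Jordan block, and $E$ the curve with an automorphism of order six. Then $f$ descends to the quotient of $E^3$ by the diagonal action of this automorphism, and the quotient is rational~\cite{OT}. So the growth $n^{2d-2}=n^4$ is attained by a birational map of $\P^3$.
\end{example}

\section{Subexponential growth}\label{S-zero}

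We now prove Theorem~\ref{TC}, with $M=d\,\tau^d$ as before. The idea is to run the maximum principle in $d$ variables, using the square of a Vandermonde determinant as a model for the barrier. In view of Example~\ref{E-proj}, we obtain the following effective statement.

\begin{corollary}
Let $f$ be a dominant rational selfmap of $\P^d$ of degree $m$. If
\[
\deg_1(f^n)>\bigl(1+d^{d+1}m^{d(d-1)}n\bigr)^{2d-2}
\]
for a single value of $n$, then the degrees of the iterates of $f$ grow exponentially.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{TC}]
Since $\la_1=1$, concavity gives $e=\la_d=1$. For $n=(n_1,\dots,n_d)\in\N^d$, set
\[
x(n)=\log(\om_{n_1}\cdots\om_{n_d}).
\]
By (P1), $x$ is unchanged when the same integer is added to all the $n_i$. We extend $x$ to $\Z^d$ so as to keep this property. Fix $\e>0$, let $\psi_\e(t)=\psi(t)+\e t$, and set
\[
y(n)=\sum_{i<j}\psi_\e(|n_i-n_j|).
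\]
It suffices to prove that $x\le y$, and then let $\e\to0$.

Suppose that $x-y$ is positive somewhere. By~\eqref{e-rough} and the assumption $\la_1=1$, it tends to $-\infty$ as $\max n_i-\min n_i\to\infty$. Hence it attains a positive maximum, at a point $n$ that we may take in $\N^d$. The $n_i$ are not all equal, since $x=y=0$ on the diagonal. Let $S$ be the set of indices for which $n_i$ is largest, $S'$ its complement, and $\mathbf 1_S\in\Z^d$ the indicator vector of $S$. For $i\in S$ and $j\in S'$, write $t_{ij}=n_i-n_j\ge1$. We estimate
\[
\Delta=2x(n)-x(n+\mathbf 1_S)-x(n-\mathbf 1_S)
\]
in two ways.

By maximality and~\eqref{e-psi},
\begin{equation}\label{e-low}
\Delta\ge2y(n)-y(n+\mathbf 1_S)-y(n-\mathbf 1_S)
=-\sum_{i,j}\partial^2\psi(t_{ij})
\ge2M^2\sum_{i,j}\exp(-\psi(t_{ij})),
\end{equation}
where the sums are over $i\in S$ and $j\in S'$.

On the other hand, set $\a_i=\om_{n_i}$ and $\a_i'=\om_{n_i+1}$ for $i\in S$, and $\b_j=\om_{n_j}$ and $\b_j'=\om_{n_j+1}$ for $j\in S'$. The invariance of $x$ shows that $\Delta=[\a,\a';\b,\b']$. Proposition~\ref{P-cross}(ii) then gives $\Delta\le2\tau^{2d}\sum_{i,j}\kappa_{ij}$. Let $n^{ij}$ be the vector obtained from $n$ by replacing $n_j$ with $n_i$, and define $n^{ji}$ symmetrically. By maximality,
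\[
\log\kappa_{ij}=\tfrac12x(n^{ij})+\tfrac12x(n^{ji})-x(n)
\le\tfrac12y(n^{ij})+\tfrac12y(n^{ji})-y(n).
\]
In the last expression, all terms cancel except the one indexed by the pair $\{i,j\}$. It therefore equals $-\psi_\e(t_{ij})\le-\psi(t_{ij})$, and we obtain
\[
\Delta\le2\tau^{2d}\sum_{i,j}\exp(-\psi(t_{ij})).
\]
Since $M>\tau^d$, this contradicts~\eqref{e-low}. Hence $x\le y$.

Finally, the volume of $\om_0+\dots+\om_n$ is a sum of $(n+1)^d$ mixed degrees, each at most $(1+Mn)^{d(d-1)}$. It is therefore $O(n^{d^2})$.
\end{proof}

\section{Attraction rates}\label{S-local}

In this section we prove Theorem~\ref{TD}. In dimension two, the argument of~\cite{FJ07} rests on a fixed point theorem for trees. Here we construct an approximate fixed point by a monotone iteration, and bound it from below by means of the rank of its value group.

\subsection{Setup}
Let $R=k[[x_1,\dots,x_d]]$, where now $d\ge1$. Denote by $\fm$ its maximal ideal and by $\nu_\fm$ the order of vanishing at the origin. The germ $f$ is given by a local $k$-algebra endomorphism $f^*$ of $R$, and $c(f)=\nu_\fm(f^*\fm)$. Since $c(f^{n+m})\ge c(f^n)c(f^m)$, the limit $c_\infty\in[1,\infty]$ exists and equals $\sup_nc(f^n)^{1/n}$. This gives the upper bound in Theorem~\ref{TD}.

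As in~\cite{FJ04}, a \emph{valuation} is a function $\nu:R\to[0,\infty]$ that vanishes on $k^*$, takes the value $\infty$ at $0$, and satisfies $\nu(PQ)=\nu(P)+\nu(Q)$ and $\nu(P+Q)\ge\min\{\nu(P),\nu(Q)\}$. Valuations are ordered pointwise, and we write $f_*\nu=\nu\circ f^*$. Note that $\nu(P)\ge\nu_\fm(P)\,\nu(\fm)$ when $P\ne0$ and $\nu(\fm)<\infty$.

We shall use Abhyankar's inequality~\cite{Ab} in the following form. If $\nu$ is finite on $R\setminus\{0\}$ and $\nu(\fm)>0$, then its finite values span a $\Q$-vector space of dimension at most $d$.

\subsection{Generic translation}
Write $P(x+t)=\sum_ID^IP(x)\,t^I$ for the Taylor expansion of $P\in R$, and define
\[
S\nu(P)=\min_I\bigl(\nu(D^IP)+|I|\bigr).
\]
This is the composition of the ring homomorphism $P\mapsto P(x+t)$ with the Gauss extension of $\nu$ to $R[[t]]$. Hence $S\nu$ is a valuation. The operation is a case of the action of a group on a Berkovich space~\cite[\S5.2]{Be}. The map $S$ preserves the partial ordering, and
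\begin{equation}\label{e-S}
\min\{\nu,1\}\le S\nu\le\min\{\nu,\nu_\fm\}.
\end{equation}
For the bound by $\nu_\fm$, note that $D^IP$ is a unit for some $I$ with $|I|=\nu_\fm(P)$. For the same reason, only the indices with $|I|\le\nu_\fm(P)$ matter in the minimum.

\subsection{The approximate fixed point}
\begin{proposition}\label{P-local}
Let $s$ be a transcendental number with $1<s<c_\infty$. There exists a valuation $\nu$ such that $\nu\le\nu_\fm$, $f_*\nu\ge s\nu$ and $\nu(\fm)\ge s^{1-d}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{TD}]
The result is clear if $c_\infty=1$. Otherwise, take $s$ and $\nu$ as in the proposition. Then
\[
c(f^n)=\nu_\fm(f^{n*}\fm)\ge\nu(f^{n*}\fm)\ge s^n\nu(\fm)\ge s^{n-d+1}.
\]
Taking $n=d$ shows that $c_\infty\le c(f^d)<\infty$. We conclude by letting $s\to c_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-local}]
Set $\nu_0=\nu_\fm$ and $\nu_{n+1}=S(s^{-1}f_*\nu_n)$. By~\eqref{e-S} we have $\nu_1\le\nu_0$, so the sequence $(\nu_n)$ decreases to a valuation $\nu\le\nu_\fm$. For $P\ne0$, the minimum defining $\nu_{n+1}(P)$ is over a finite set that does not depend on $n$. Therefore $\nu=S(s^{-1}f_*\nu)$. By~\eqref{e-S}, it follows that $f_*\nu\ge s\nu$, and that
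\begin{equation}\label{e-eigen}
\nu(f^*P)=s\,\nu(P)\quad\text{whenever $\nu(P)<1$}.
\end{equation}

We first show that $\nu(\fm)>0$. Pick $N\ge1$ with $c(f^N)\ge s^N$. Applying the lower bound in~\eqref{e-S} $N$ times gives
\[
\nu_{n+N}(P)\ge\min\{s^{-N}\nu_n(f^{N*}P),\,s^{1-N}\}.
\]
For $P\in\fm$ we have $\nu_n(f^{N*}P)\ge c(f^N)\,\nu_n(\fm)$. Hence $\nu_{n+N}(\fm)\ge\min\{\nu_n(\fm),s^{1-N}\}$. Since $\nu_0(\fm)=1$, we get $\nu(\fm)\ge s^{1-N}>0$.

Now suppose that some $P\in\fm$ has value $\gamma=\nu(P)<s^{1-d}$. Then $\gamma>0$, and $s^j\gamma<1$ for $0\le j<d$. By~\eqref{e-eigen} and induction, $\nu(f^{j*}P)=s^j\gamma$ for $0\le j\le d$. As $s$ is transcendental, these $d+1$ values are linearly independent over $\Q$. This contradicts Abhyankar's inequality.
\end{proof}

\begin{example}
For $f=(x_2,\dots,x_d,x_1^m)$ we have $c(f^n)=m^{\lfloor n/d\rfloor}$ and $c_\infty=m^{1/d}$. Both bounds in Theorem~\ref{TD} are attained for infinitely many $n$.
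\end{example}

\appendix
\section{How far does the method reach?}

\subsection{K\"ahler manifolds}
Apart from the statements about particular varieties, Sections~\ref{S-four}--\ref{S-zero} use only (P1)--(P4). Let $f$ be a dominant meromorphic selfmap of a connected compact K\"ahler manifold $X$. Take as models the compact K\"ahler manifolds $X'$ with a bimeromorphic morphism onto $X$, and replace $N^1(X')$ by $H^{1,1}(X',\R)$. Resolving graphs shows that the models form a directed system, and defines $f^*$. Properties (P1) and (P2) are standard. Property (P3) holds because a nef class of positive volume is big~\cite{DP}. Property (P4) follows from the mixed Hodge-Riemann relations~\cite{DN} by continuity. Hence Theorems~\ref{TA}, \ref{TB}, \ref{TC} and~\ref{T-gap} hold in this setting.

\subsection{The exact order of growth}
Between two vertices, we have not shown that $\deg_p(f^n)$ is comparable to $n^r\la_p^n$ for an integer $r$. This does not follow from $(*)$. Indeed, when $d=2$ and $e=1$, the sequence $(1+n)^r$ satisfies $(*)$ for every real $r\in[0,2]$. For birational surface maps, the non-integer exponents are excluded by geometric arguments~\cite{Gi,DF01}, and some additional input is needed in higher dimension as well.

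\begin{thebibliography}{HHMWW}

\bibitem[Ab]{Ab} S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956).

\bibitem[AX]{AX} M.~Abboud and J.~Xie, \emph{Dynamical degrees of twisted rational maps}, arXiv:2608.09275.

\bibitem[Be]{Be} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008).

\bibitem[BHKL]{BHKL} M.~Baker, J.~Huh, M.~Kummer and O.~Lorscheid, \emph{Lorentzian polynomials and matroids over triangular hyperfields}, preprint, 2025.

\bibitem[BV]{BV} M.~Bellon and C.-M.~Viallet, \emph{Algebraic entropy}, Comm. Math. Phys. \textbf{204} (1999).

\bibitem[Cu]{Cu} S.~D.~Cutkosky, \emph{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. \textbf{14} (2015).

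\bibitem[CX]{CX} S.~Cantat and J.~Xie, \emph{On degrees of birational mappings}, Math. Res. Lett. \textbf{27} (2020).

\bibitem[Da]{Da} N.-B.~Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. \textbf{121} (2020).

\bibitem[DaF]{DF21} N.-B.~Dang and C.~Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. \textbf{194} (2021).

\bibitem[DiF]{DF01} J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001).

\bibitem[DLOZ]{DLOZ} T.-C.~Dinh, H.-Y.~Lin, K.~Oguiso and D.-Q.~Zhang, \emph{Zero entropy automorphisms of compact K\"ahler manifolds and dynamical filtrations}, Geom. Funct. Anal. \textbf{32} (2022).

\bibitem[DN]{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{The mixed Hodge-Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal. \textbf{16} (2006).

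\bibitem[DP]{DP} J.-P.~Demailly and M.~P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004).

\bibitem[DS]{DS} T.-C.~Dinh and N.~Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. \textbf{161} (2005).

\bibitem[FJ1]{FJ04} C.~Favre and M.~Jonsson, \emph{The valuative tree}, Lecture Notes in Math. 1853, Springer, 2004; arXiv:math/0210265.

\bibitem[FJ2]{FJ07} C.~Favre and M.~Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem[FJ3]{FJ11} C.~Favre and M.~Jonsson, \emph{Dynamical compactifications of $\C^2$}, Ann. of Math. \textbf{173} (2011).

\bibitem[FW]{FW} C.~Favre and E.~Wulcan, \emph{Degree growth of monomial maps and McMullen's polytope algebra}, Indiana Univ. Math. J. \textbf{61} (2012).

\bibitem[Gi]{Gi} M.~Gizatullin, \emph{Rational $G$-surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980).

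\bibitem[GR]{GR} W.~Gignac and M.~Ruggiero, \emph{Growth of attraction rates for iterates of a superattracting germ in dimension two}, Indiana Univ. Math. J. \textbf{63} (2014).

\bibitem[GS]{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. \textbf{154} (2001).

\bibitem[HHMWW]{HHMWW} D.~Huang, J.~Huh, M.~Micha{\l}ek, B.~Wang and S.~Wang, \emph{Realizations of homology classes and projection areas}, preprint, 2025.

\bibitem[HJ]{HJ} F.~Hu and C.~Jiang, \emph{An upper bound for polynomial volume growth of automorphisms of zero entropy}, preprint, 2024.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Lin]{Lin} J.-L.~Lin, \emph{Pulling back cohomology classes and dynamical degrees of monomial maps}, Bull. Soc. Math. France \textbf{140} (2012).

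\bibitem[LU]{LU} A.~Lonjou and C.~Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. \textbf{170} (2021).

\bibitem[LX]{LX} B.~Lehmann and J.~Xiao, \emph{Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017).

\bibitem[OT]{OT} K.~Oguiso and T.~T.~Truong, \emph{Explicit examples of rational and Calabi-Yau threefolds with primitive automorphisms of positive entropy}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015).

\bibitem[Reg]{Reg} \emph{Attraction rates of local endomorphisms of two-dimensional regular local rings}, preprint, arXiv:2612.16557.

\bibitem[Si]{Si} J.~H.~Silverman, \emph{Dynamical degree, arithmetic entropy, and canonical heights for dominant rational self-maps of projective space}, Ergodic Theory Dynam. Systems \textbf{34} (2014).

\bibitem[Tr]{Tr} T.~T.~Truong, \emph{Relative dynamical degrees of correspondences over a field of arbitrary characteristic}, J. Reine Angew. Math. \textbf{758} (2020).

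\bibitem[Ur]{Ur} C.~Urech, \emph{Remarks on the degree growth of birational transformations}, Math. Res. Lett. \textbf{25} (2018).

\bibitem[Xie]{Xie} J.~Xie, \emph{Algebraic dynamics and recursive inequalities}, preprint, 2024.

\end{thebibliography}

\end{document}
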